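\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\Ci{C^\infty}
\def\dd{\partial}
\def\Tr{{\rm Tr}}
\def\res{{\rm res}}
\def\supp{{\rm supp}\,}
\def\End{{\rm End}}
\def\Aa{{\mathcal A}}
\def\Ff{{\mathcal F}}
\def\Gg{{\mathcal G}}
\def\Hh{{\mathcal H}}
\def\Ll{{\mathcal L}}
\def\Tt{{\mathcal T}}
\def\Vv{{\mathcal V}}
\def\Ww{{\mathcal W}}
\def\Eu{{\mathfrak E}}
\def\vv{{\mathfrak v}}
\def\qq{{\mathsf q}}
\def\mm{{\mathsf m}}
\def\wT{{}^{w}T^*}
\def\cutoffint{-\hskip -12pt\int}
\def\noi{\noindent}

\begin{document}

\title[Zeta functions on stratified spaces]
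{A Laurent expansion for zeta functions on stratified spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a complete heat trace expansion for the Hodge Laplacian on a compact stratified space of any depth, for every iterated conic metric and for both the minimal and the maximal ideal boundary condition. No Witt condition and no hypothesis on the spectra of the links is needed. The zeta function is meromorphic in the plane, and its Laurent coefficients at zero are finite-part integrals corrected by residues. For curvilinear polyhedra of any dimension we show that the expansion contains no logarithms.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be the resolution of a compact smoothly stratified space of dimension $n$ and depth $k$, and let $g$ be an iterated conic, or {\it wedge}, metric on it. The model for $g$ near a stratum is
$$dy^2+dx^2+x^2g_L,$$
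where $y$ runs along the stratum and $g_L$ is a metric of the same kind on a link $L$ of smaller depth. The exterior derivative has two canonical closed extensions to $L^2$ forms, $d_{\min}$ and $d_{\max}$. Either of them defines a Hodge Laplacian $\Delta=dd^*+d^*d$ with discrete spectrum. On a manifold with boundary these are the relative and the absolute Laplacians.

For a closed manifold it is classical \cite{MS,Se} that $\Tr\,e^{-t\Delta}$ has an asymptotic expansion as $t\to0+$ and that $\Tr\,\Delta^{-z}$ extends meromorphically to $\C$. The problem of extending this to stratified spaces goes back to Cheeger \cite{Ch}, who treated conical singularities and piecewise flat spaces. Br\"uning and Seeley dealt with cones \cite{BS1}, and with Friedrichs extensions near a single stratum \cite{BS2}. Mazzeo and Vertman \cite{MV} constructed the heat kernel on forms in depth one, under a constancy assumption on the eigenvalues of the links. In arbitrary depth, expansions were obtained by Albin and Gell-Redman \cite{AG} and by Hartmann, Lesch and Vertman \cite{HLV}. Both works assume a spectral form of the Witt condition, that is, a gap around zero in the spectra of the operators on the links. Such hypotheses control the indicial roots, which in general vary along the strata, cross each other and enter the range where $d_{\min}$ and $d_{\max}$ can differ.

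\vskip 2mm

Here we remove all of these hypotheses. Let $a$ be a smooth endomorphism of the bundle of wedge forms, for instance the projection onto the forms of one degree. Put $\zeta(a,z)=\Tr(a\,\Delta^{-z})$, where $\Delta^{-z}$ is zero on $\ker\Delta$.

\vskip 3mm

\noi{\bf Theorem}\ {\it For every wedge metric on $X$, and for $d=d_{\min}$ or $d=d_{\max}$, there is an asymptotic expansion
\begin{equation}\label{e:intro1}
\Tr(a\,e^{-t\Delta})\ \sim\ \sum_{j=0}^\infty\ \sum_{l=0}^{k}\ c_{j,l}(a)\ t^{(j-n)/2}\,\log^l t,\qquad t\to0+.
\end{equation}
The function $\zeta(a,z)$ extends meromorphically to $\C$. Its poles lie among the points $(n-j)/2$ and have order at most $k+1$. At $z=0$ the order is at most $k$.}

\vskip 3mm

\noi This is contained in Theorems \ref{t:heat} and \ref{t:laurent}. In particular, determinants and analytic torsion can be defined on every such space (Corollary \ref{c:torsion}).

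There is a parallel with the analysis by Paycha and Scott \cite{PS} of the canonical trace \cite{KV} of a holomorphic family of symbols $\sigma(z)$ of order $\alpha(z)$. They isolate the one singular term of the regularized integral, a residue divided by $\alpha(z)-\alpha(z_0)$, and carry out the division. When $\alpha$ is linear with slope $q$, the coefficient of $(z-z_0)^m/m!$ comes out as
\begin{equation}\label{e:PS}
\cutoffint\sigma^{(m)}(z_0)\ -\ \frac{1}{q\,(m+1)}\ \res\big(\sigma^{(m+1)}(z_0)\big).
\end{equation}
Their denominators are found by splitting a symbol into homogeneous components. We have no such symbol at the singular strata, but the denominators survive. A stratum of dimension $b$ contributes the order functions $2z+j-b$, $j\ge0$, and we obtain these from Euler's relation for the dilations centred on that stratum. Carrying out all the divisions continues $\zeta(a,z)$ to the plane (see \eqref{e:division}). It also gives the following form of \eqref{e:PS}, with one residue for each possible power of the logarithm.

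\vskip 3mm

\noi{\bf Theorem}\ {\it The coefficient of $z^m$ in the Laurent expansion of $\zeta(a,z)$ at zero is
$$\frac1{m!}\ \cutoffint_0^\infty\sigma^{(m)}(0)\,d\mu\ +\ \sum_{l=0}^k\frac{l!}{2^{l+1}\,(m+l+1)!}\ \res_l^{(m+l+1)}(0).$$
Here $\sigma(z)$ is the holomorphic family \eqref{e:sigma} in the spectral parameter $\mu$, and $\res_l(z)$ is the coefficient of $\mu^{-2z-1}\log^l\mu$ in its expansion. Terms containing a derivative of negative order are omitted.}

\vskip 3mm

Logarithms do occur in \eqref{e:intro1}, already for isolated cones \cite{Ch}. They arise when the order functions of nested strata vanish at the same point. For polyhedra the strata can be separated from one another, and this does not happen. By a {\it curvilinear polyhedron} we mean a compact subset of a closed Riemannian manifold which is locally diffeomorphic to a union of closed coordinate orthants. Examples are manifolds with corners with any smooth metric, and curvilinear polygons with angles in $(0,\pi)\cup(\pi,2\pi)$. Dihedral angles may be reentrant and may vary along the edges.

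\vskip 3mm

\noi{\bf Theorem}\ {\it On a curvilinear polyhedron of dimension $n$, the relative and absolute Hodge Laplacians, and in particular the Dirichlet and Neumann Laplacians, satisfy
$$\Tr(a\,e^{-t\Delta})\ \sim\ \sum_{j=0}^\infty c_j(a)\,t^{(j-n)/2}$$
for every smooth endomorphism $a$. Their zeta functions have simple poles and are regular at zero.}

\vskip 3mm

\noi This is Theorem \ref{t:poly}. Flat polygons and polyhedra were studied in \cite{Fe,Ka,MS,Ch}. In dimension two, Nursultanov, Rowlett and Sher \cite{NRS} constructed the heat kernel of a curvilinear polygon and computed three terms of the trace. Their construction allows logarithms in later terms. The fourth term is treated by Looi and Sher \cite{LS}. To our knowledge no complete expansion was known for the Dirichlet Laplacian on a general curvilinear polyhedron in $\R^3$.

We use three ideas from elsewhere. Continuing a zeta function by commutators with functions and vector fields is Higson's method for closed manifolds \cite{Hi}. Treating a change of metric as a bounded perturbation, with $d$ held fixed, is familiar from \cite{BL,AKM}. The comparison of models in Section 2 is a form of Kac's principle of not feeling the boundary \cite{Ka}. The one substantial result that we quote is the eigenvalue bound in Proposition \ref{p:weyl}. We construct no parametrix, and we do not obtain closed formulae for the contributions of the strata to the coefficients.

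\section{Holomorphic families of traces and the Laurent expansion}

\subsection{Wedge metrics and ideal boundary conditions}

A compact smoothly stratified space has a resolution $X$. This is a compact manifold with corners whose interior is the regular part and whose boundary hypersurfaces fibre over the singular strata. It carries a wedge cotangent bundle $\wT X$, whose sections are smooth $1$-forms; see \cite{ALMP,AG}. We use only the following inductive description.

Over the interior, $\wT X=T^*X$. Every boundary point has a neighbourhood
\begin{equation}\label{e:chart}
U=B^b_y\times[0,1)_x\times L
\end{equation}
in which it lies on $\{x=0\}$. Here $B^b$ is a ball in a stratum of dimension $b$, and $L$ is the resolution of a compact stratified space of smaller depth. Over $U$ the bundle $\wT X$ is spanned by the forms $dy_j$, $dx$ and $x\,\omega$, with $\omega$ a section of $\wT L$. At most $k$ boundary hypersurfaces meet at any point. We allow $L$ to be a point, which gives an ordinary boundary.

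\begin{defn}
A wedge metric is any positive definite bundle metric on $\wT X$ which is smooth up to the boundary.
\end{defn}

On the interior, $d_{\min}$ is the $L^2$ closure of $d$ on compactly supported smooth forms. The domain of $d_{\max}$ consists of all $L^2$ forms $u$ with $du\in L^2$. Both define Hilbert complexes \cite{BL}.

\begin{prop}[{\cite[Theorem 1.1]{AC}}]\label{p:weyl}
Let a stratum of a compact Thom--Mather stratification carry an adapted metric, that is, one which is locally quasi-isometric to the iterated conic models. Then the Laplacians of $d_{\min}$ and $d_{\max}$ have discrete spectrum, and their eigenvalues satisfy $\liminf_j\lambda_j\,j^{-\vartheta}>0$ for some $\vartheta>0$.
\end{prop}

Wedge metrics are adapted, by compactness. So that the same arguments apply in Section 2, we work until the end of \S\ref{s:graph} in a slightly more general setting.

Let $Y$ be a compact manifold with corners of dimension $n$. Let $E\to Y$ be a real vector bundle with a smooth metric $g$, and with a bundle map $E\to T^*Y$ which is an isomorphism over the interior. Let $\Omega$ be an open subset of the interior. Let $\Hh$ be the space of complex $L^2$ forms on $\Omega$, and let $d$ be $d_{\min}$ or $d_{\max}$ on $\Hh$. We assume that
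\begin{equation}\label{e:weyl}
(\Delta+1)^{-p}\ \text{ is of trace class for some integer } p\ge2 .
\end{equation}
For a stratified space we take $Y=X$, $E=\wT X$ and $\Omega$ the interior. Then \eqref{e:weyl} follows from Proposition \ref{p:weyl}.

Let $\Ff$ be the algebra of real $f\in\Ci(Y)$ with $df\in\Gamma(E)$. Multiplication by such a function preserves the domains of $d$ and $d^*$.

Let $\Vv$ be the set of real smooth vector fields $V$ on $Y$ which are tangent to the boundary, whose flow preserves $\Omega$, and whose Lie derivative $\Ll_V$ preserves $\Gamma(E)$. The flow of $V\in\Vv$ lifts to a smooth linear flow on $E$. Pull-back by it is therefore a strongly continuous group $U_\tau$ of bounded operators on $\Hh$, and $U_\tau$ commutes with $d$.

The $L^2$ product of the pulled back metric is $\langle G_\tau\,\cdot,\cdot\rangle$, where $G_\tau\in\Ci(Y,\End\,\Lambda E)$ depends smoothly on $\tau$. Its derivative $G_V$ at $\tau=0$ is determined by the pointwise identity
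\begin{equation}\label{e:G}
\Ll_V\big((u,u')\,{\rm dvol}\big)=\big((\Ll_Vu,u')+(u,\Ll_Vu')+(G_Vu,u')\big)\,{\rm dvol}.
\end{equation}

We shall work on $\Hh\oplus\Hh$, with matrix units $e_{ij}$. Let $\Aa$ be the algebra of smooth endomorphisms of $\Lambda E\otimes\C^2$ over $Y$. The operators $U_\tau$ and $G_V$, and the operator $\qq$ of multiplication by the form degree, act diagonally.

\subsection{Euler operators}

On $\R^n$ the operator $\sum_j(\Ll_{y_j\dd_j}-y_j\Ll_{\dd_j})$ acts on $1$-forms as the identity. At each point it is the generator of the dilations centred at that point. The next definition extends this to a stratum.

\begin{defn}\label{d:euler}
Let $w,v_1,\ldots,v_s\in\Ff$, and let $\vv$ be the ideal of $\Ci(Y)$ generated by the $v_i$. For a finite sum $\Eu=\sum_\alpha f_\alpha\Ll_{V_\alpha}$ with $f_\alpha\in\Ff$ and $V_\alpha\in\Vv$, put
$$N=\sum_\alpha f_\alpha V_\alpha,\qquad c=\sum_\alpha V_\alpha(f_\alpha).$$
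We call $\Eu$ an Euler operator of weight $w$ and dimension $b$ modulo $\vv$ if
\begin{equation}\label{e:euler}
\Eu\omega-w\omega\in\vv\,\Gamma(E)\ \text{ for all }\omega\in\Gamma(E),\qquad N\in\vv\,\Gamma(TY),\qquad c+bw\in\vv .
\end{equation}
\end{defn}

\begin{lem}\label{l:G}
For such an operator and any $a\in\Aa$,
$$\sum_\alpha f_\alpha G_{V_\alpha}-w\,(n-2\qq)\in\vv\Aa,\qquad \sum_\alpha f_\alpha[\Ll_{V_\alpha},a]-w\,[\qq,a]\in\vv\Aa .$$
\end{lem}
\begin{proof}
By a partition of unity it is enough to argue locally. In an orthonormal frame of $E$ we have $\Eu=N+w+B$, where the matrix $B$ has entries in $\vv$. Now $\Eu$ is a derivation. In the induced frame of $\Lambda E$ it therefore equals $N+w\qq$ up to a matrix with entries in $\vv$, and it multiplies ${\rm dvol}$ by $nw+{\rm tr}\,B$. Since $N$ maps $\Ci(Y)$ into $\vv$, the first assertion follows from \eqref{e:G}, and the second is immediate.
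\end{proof}

The geometry of a stratified space enters through the following statement, proved in Appendix A.

\begin{prop}\label{p:euler}
Let $\mm\in X$ lie on exactly $h$ boundary hypersurfaces. Let $b_0<\cdots<b_{h-1}$ be the dimensions of the corresponding strata, and put $b_h=n$. Then for $0\le i\le h$ there is an Euler operator $\Eu_i$ on $X$, of weight $w_i$ and dimension $b_i$ modulo a single function $v_i$, such that on a neighbourhood $O$ of $\mm$
$$w_0=1,\qquad v_i=w_{i+1}\quad(i<h),\qquad v_h=0 .$$
\end{prop}

\subsection{The graph projection}\label{s:graph}

The domain of $\Delta$ changes with the metric, but the graph of $d$ does not. We therefore express everything through the projection onto this graph. For $\mu$ in the sector $\Sigma=\{|\arg\mu|<3\pi/8\}$ put
$$\Pi=\Pi(\mu)=\begin{pmatrix}\mu^2(d^*d+\mu^2)^{-1}&\mu\,d^*(dd^*+\mu^2)^{-1}\\[1mm] \mu\,d\,(d^*d+\mu^2)^{-1}&dd^*(dd^*+\mu^2)^{-1}\end{pmatrix},\qquad\Pi'=1-\Pi .$$
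By the spectral theorem $\Pi$ is holomorphic and uniformly bounded on $\Sigma$. It is the idempotent with range and kernel
$$\Gamma=\{(u,\mu^{-1}du)\},\qquad\Gamma'=\{(-\mu^{-1}d^*u,u)\}.$$
Checking on each summand of the Hodge decomposition gives
$$Q:=\mu^2(\Delta+\mu^2)^{-1}\oplus0=e_{11}\Pi e_{11}-e_{12}\Pi e_{21}.$$

Let $\Ww^0$ be the algebra of operator valued functions of $\mu$ generated by $\Aa$ and $\Pi$. Let $\Ww^r$ be the span of the products $W_0QW_1Q\cdots QW_r$ with $W_i\in\Ww^0$. We call their elements {\it words}. Write $\theta=\mu\dd_\mu$, and for $V\in\Vv$ put
$$\delta_VW=\frac{d}{d\tau}\Big|_{\tau=0}U_\tau WU_\tau^{-1}.$$
For $a\in\Aa$ this derivative exists in norm and equals $[\Ll_V,a]$. For $f\in\Ff$ put $\varepsilon_f=e_{21}\otimes(df\wedge)\in\Aa$.

\begin{lem}\label{l:rules}
The derivative $\delta_V\Pi$ exists in norm, and
\begin{align}
\delta_V\Pi&=\Pi\,G_V\,\Pi',\label{e:r1}\\
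\theta\Pi&=-\Pi'e_{22}\Pi-\Pi e_{22}\Pi',\label{e:r2}\\
\theta\Pi+[\qq,\Pi]&=-2\,\Pi\,\qq\,\Pi',\label{e:r3}\\
[f,\Pi]&=\mu^{-1}\big(\Pi\varepsilon_f^*\Pi'-\Pi'\varepsilon_f\Pi\big).\label{e:r4}
\end{align}
Consequently $\theta$, $\delta_V$ and $\mu[f,\cdot\,]$ preserve $\Ww^0$ and map $\Ww^r$ to $\Ww^{r-1}$.
\end{lem}
\begin{proof}
Suppose that the range of an idempotent is moved by bounded operators with derivative $A$ at the identity, and its kernel by bounded operators with derivative $A'$. Differentiating $\Pi\xi=\xi$ on the range and $\Pi\eta=0$ on the kernel shows that the derivative of $\Pi$ is $\Pi'A\Pi-\Pi A'\Pi'$.

Now $U_\tau\Gamma=\Gamma$. Also $U_\tau d^*U_\tau^{-1}$ is the adjoint of $d$ for the pulled back metric, so it equals $G_\tau^{-1}d^*G_\tau$. Hence $U_\tau\Gamma'=G_\tau^{-1}\Gamma'$, and for small $\tau$
$$U_\tau\Pi U_\tau^{-1}=\Pi\,(\Pi G_\tau\Pi+\Pi')^{-1}\,\Pi G_\tau .$$
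This is smooth in norm, and \eqref{e:r1} follows with $A=0$, $A'=-G_V$.

Next, $\Gamma(\mu)={\rm diag}(1,\mu^{-1})\Gamma(1)$ and $\Gamma'(\mu)={\rm diag}(1,\mu)\Gamma'(1)$. This gives \eqref{e:r2}. The operator $\qq-e_{22}$ preserves $\Gamma$ and $\Gamma'$, so it commutes with $\Pi$. We may therefore replace $e_{22}$ by $\qq$ in \eqref{e:r2}. Adding $[\qq,\Pi]=\Pi'\qq\Pi-\Pi\qq\Pi'$ gives \eqref{e:r3}.

Finally, by the Leibniz rules for $d$ and $d^*$, the operator $f+\mu^{-1}\varepsilon_f$ preserves $\Gamma$ and $f+\mu^{-1}\varepsilon_f^*$ preserves $\Gamma'$. Thus
$$\Pi'f\Pi=-\mu^{-1}\Pi'\varepsilon_f\Pi,\qquad\Pi f\Pi'=-\mu^{-1}\Pi\varepsilon_f^*\Pi',$$
and \eqref{e:r4} is the difference of these identities.
\end{proof}

From now on $O$-estimates in $\mu$ are uniform for $\mu\in\Sigma$, $|\mu|\ge1$. By \eqref{e:weyl} the Schatten norm $\|Q\|_p$ is $O(|\mu|^2)$. H\"older's inequality then shows that for $W\in\Ww^p$ and any bounded function $\varphi$ the trace
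$$T(W;\varphi)=\Tr(\varphi W)$$
is defined and holomorphic in $\mu$, and that
\begin{equation}\label{e:bound}
|T(W;\varphi)|\le C_W\,\|\varphi\|_\infty\,|\mu|^{2p}.
\end{equation}

\begin{lem}\label{l:trace}
If $W\in\Ww^{p+1}$, $V\in\Vv$ and $\varphi\in\Ci(Y)$, then $T(\delta_VW;\varphi)=-T(W;V\varphi)$.
\end{lem}
\begin{proof}
Each factor of $U_\tau WU_\tau^{-1}$ is differentiable in operator norm. Moreover $U_\tau QU_\tau^{-1}$ is continuous in the norm $\|\cdot\|_p$, because $U_\tau$ and its adjoint are strongly continuous. Expand the difference quotient of the product as a telescoping sum. Each term contains at least $p$ undifferentiated factors $Q$, so the quotient converges in trace norm. It remains to differentiate the identity $\Tr(\varphi\,U_\tau WU_\tau^{-1})=\Tr\big((U_{-\tau}\varphi)\,W\big)$.
\end{proof}

The next proposition replaces the homogeneity of a symbol.

\begin{prop}\label{p:main}
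Let $\Eu$ be an Euler operator as in Definition \ref{d:euler}, and let $W\in\Ww^r$ with $r\ge p+2$. There are words $W_1',\ldots,W_s',W''\in\Ww^{r-2}$ such that for all $\varphi\in\Ci(Y)$
\begin{equation}\label{e:main}
\theta\,T(W;w\varphi)+T(W;N\varphi+c\varphi)=\sum_{i}T(W_i';v_i\varphi)+\mu^{-1}T(W'';\varphi).
\end{equation}
\end{prop}
\begin{proof}
For any word $C$ put
$$\rho(C)=\sum_\alpha f_\alpha\,\delta_{V_\alpha}C-w\,\big(\theta C+[\qq,C]\big).$$
Write $\Ww^r_+=\sum_iv_i\Ww^r+\mu^{-1}\Ww^r$. We claim that $\rho(W)\in\Ww_+^{r-2}$.

For $a\in\Aa$, Lemma \ref{l:G} gives $\rho(a)\in\Ww^0_+$. By \eqref{e:r4}, functions in $\Ff$ commute with $\Pi$ modulo $\mu^{-1}\Ww^0$. So \eqref{e:r1} and Lemma \ref{l:G} give, modulo $\Ww^0_+$,
$$\sum_\alpha f_\alpha\,\delta_{V_\alpha}\Pi\ \equiv\ \Pi\Big(\sum_\alpha f_\alpha G_{V_\alpha}\Big)\Pi'\ \equiv\ w\,\Pi\,(n-2\qq)\,\Pi'\ =\ -2w\,\Pi\qq\Pi'.$$
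By \eqref{e:r3} this says that $\rho(\Pi)\in\Ww^0_+$.

For a product of words, the Leibniz rule gives
\begin{align*}
\rho(C_1\cdots C_l)=\ &\sum_jC_1\cdots C_{j-1}\,\rho(C_j)\,C_{j+1}\cdots C_l\\
&+\sum_{j}\sum_\alpha[f_\alpha,C_1\cdots C_{j-1}]\,(\delta_{V_\alpha}C_j)\,C_{j+1}\cdots C_l\\
&-\sum_j[w,C_1\cdots C_{j-1}]\,\big(\theta C_j+[\qq,C_j]\big)\,C_{j+1}\cdots C_l .
\end{align*}
In the first line, move each $v_i$ to the left, at the cost of a commutator. Each commutator with a function yields a factor $\mu^{-1}$ and alters one $C_j$ at a time. It follows first that $\rho(\Ww^0)\subset\Ww^0_+$. It then follows that $\rho(W)\in\Ww^{r-2}_+$, since every resulting term alters at most two of the factors of $W$.

Now multiply by $\varphi$ and take the trace. The commutator $[\qq,W]$ contributes nothing. By Lemma \ref{l:trace},
$$\sum_\alpha T(\delta_{V_\alpha}W;f_\alpha\varphi)=-T(W;N\varphi+c\varphi).$$
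Thus the left side of \eqref{e:main} equals $-\Tr(\varphi\,\rho(W))$.
\end{proof}

\subsection{A functional equation and the heat trace}

We return to the stratified space $X$. For a point $\mm$ as in Proposition \ref{p:euler} and an integer $J\ge1$, put
$$D_J(\xi)=\prod_{j=0}^{J-1}\ \prod_{i=0}^h\ (\xi+j-b_i).$$

\begin{thm}\label{t:fe}
If $\varphi\in C_c^\infty(O)$ and $W\in\Ww^r$ with $r\ge p+2(h+1)J$, then
$$D_J(\theta)\,T(W;\varphi)=O(|\mu|^{2p-J}).$$
\end{thm}
\begin{proof}
Let $\Tt^r_i$ be the span of the functions $T(W;w_i\varphi)$ with $W\in\Ww^r$ and $\varphi\in C_c^\infty(O)$. Put $\Tt^r_{h+1}=0$. For the operator $\Eu_i$, the conditions \eqref{e:euler} give
$$N\varphi+c\varphi\in-b_iw_i\varphi+v_i\,C_c^\infty(O).$$
On $O$ we have $v_i=w_{i+1}$ for $i<h$, and $v_h=0$. Hence \eqref{e:main} yields
$$(\theta-b_i)\,\Tt_i^r\ \subset\ \Tt_{i+1}^{r-2}+\mu^{-1}\Tt_0^{r-2}.$$
Also $\theta\,\Tt^r_0\subset\Tt_0^{r-1}$. Applying the factors for $i=0,\ldots,h$ in turn, we obtain
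$$D_1(\theta)\,\Tt_0^r\subset\mu^{-1}\,\Tt_0^{r-2(h+1)}.$$
Since $D_1(\theta+j)\,\mu^{-j}=\mu^{-j}D_1(\theta)$, iteration gives $D_J(\theta)\Tt^r_0\subset\mu^{-J}\Tt_0^p$. The theorem follows from \eqref{e:bound}, as $w_0=1$ on $O$.
\end{proof}

We pass from this equation to an expansion by an elementary lemma, proved in Appendix B.

\begin{lem}\label{l:ode}
Let $F$ be holomorphic on $\Sigma$, and let $D$ be a nonzero polynomial with real roots. Suppose that $D(\theta)F=O(|\mu|^\beta)$. Then for every $\epsilon>0$
$$F(\mu)=\sum_{\nu>\beta}\mu^\nu P_\nu(\log\mu)+O(|\mu|^{\beta+\epsilon}).$$
The sum is over the roots $\nu$ of $D$, and $P_\nu$ is a polynomial of degree less than the multiplicity of $\nu$.
\end{lem}

\begin{thm}\label{t:heat}
Let $a\in\Ci(X,\End(\Lambda\,\wT X\otimes\C))$. Then $\Tr(a\,e^{-t\Delta})$ has an expansion \eqref{e:intro1}. The term $t^{-\nu/2}\log^lt$ can occur only if some $l$ boundary hypersurfaces meet whose strata all have dimension at least $\nu$.
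\end{thm}
\begin{proof}
By a partition of unity on $X$ we may replace $a$ by $\varphi a$, with $\varphi$ as in Theorem \ref{t:fe}. Fix $J$, and take $K\ge p+2(k+1)J$. Apply that theorem to the word $aQ^K$. The roots of $D_J$ are integers $\nu\le n$, and the multiplicity of $\nu$ is at most the number of $i$ with $b_i\ge\nu$. By Lemma \ref{l:ode},
\begin{equation}\label{e:resolvent}
\Tr(\varphi a\,Q^K)=\sum_{2p-J<\nu\le n}\mu^\nu P_\nu(\log\mu)+O(|\mu|^{2p-J+1/2}),
\end{equation}
where $\deg P_\nu$ is at most the number of $i<h$ with $b_i\ge\nu$.

With $\lambda=\mu^2$ we have
$$\Tr(\varphi a\,e^{-t\Delta})=\frac{(K-1)!}{2\pi i}\ t^{1-K}\int e^{t\lambda}\,\lambda^{-K}\,\Tr(\varphi a\,Q^K)\,d\lambda .$$
The contour comes in along $\arg\lambda=-2\pi/3$, follows the circle $|\lambda|=1/t$ through the positive axis, and leaves along $\arg\lambda=2\pi/3$. Substitute $\lambda\mapsto\lambda/t$. The term $\mu^\nu P_\nu(\log\mu)$ then gives $t^{-\nu/2}$ times a polynomial in $\log t$ of degree at most $\deg P_\nu$. The remainder gives $O(t^{J/2-p-1/4})$.

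The left side does not depend on $J$ or $K$. Since $J$ is arbitrary and asymptotic expansions are unique, the theorem follows.
\end{proof}

\subsection{A Laurent expansion for the zeta function}

Let $H$ be the orthogonal projection onto $\ker\Delta$. For large $K$ put $F(\mu)=\Tr(aQ^K)-\Tr(aH)$. This function and its $\theta$-derivatives are $O(\mu^{2K})$ as $\mu\to0+$. Define
\begin{equation}\label{e:sigma}
\sigma(z)(\mu)=\gamma(z)\,\mu^{-2z-1}F(\mu),\qquad\gamma(z)=\frac{2\,\Gamma(K)}{\Gamma(z)\,\Gamma(K-z)} .
\end{equation}
Euler's beta integral, applied to each eigenvalue, gives
\begin{equation}\label{e:mellin}
\zeta(a,z)=\int_0^\infty\sigma(z)(\mu)\,d\mu,\qquad p<{\rm Re}\,z<K .
\end{equation}

Suppose for a moment that $a$ is supported in one of the neighbourhoods $O$. Take $J>n$, so that $D_J(\theta)$ annihilates constants, and take $K\ge p+2(k+1)J$. Integrating by parts in \eqref{e:mellin}, we find
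\begin{equation}\label{e:division}
\zeta(a,z)=\frac{\gamma(z)}{\prod_{j<J}\prod_{i\le h}(2z+j-b_i)}\int_0^\infty\mu^{-2z-1}\,D_J(\theta)\,\Tr(aQ^K)\,d\mu .
\end{equation}
By Theorem \ref{t:fe} this integral converges for $p-J/2<{\rm Re}\,z<K$. So, as in \cite{PS}, all the poles come from an explicit division by order functions.

For general $a$, fix $K$ so large that \eqref{e:resolvent} holds with $J=2p+1$. Summing over a partition of unity gives
\begin{equation}\label{e:F}
F(\mu)=\sum_{\nu=1}^n\mu^\nu P_\nu(\log\mu)+\sum_{l=0}^k\kappa_l\log^l\mu+O(\mu^{-1/2}),\qquad\mu\to+\infty .
\end{equation}
Put $\res_l(z)=\gamma(z)\kappa_l$. The finite-part integral $\cutoffint_0^\infty$ is the constant term in the expansion of $\int_0^R$ in powers of $R$ and $\log R$ as $R\to\infty$.

\begin{thm}\label{t:laurent}
The function $\zeta(a,z)$ extends meromorphically to $\C$. Its poles lie among the points $(n-j)/2$, $j\ge0$. They have order at most $k+1$, and at most $k$ at the non-positive integers. The coefficient of $z^m$ in the Laurent expansion at zero is
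\begin{equation}\label{e:laurent}
\frac1{m!}\ \cutoffint_0^\infty\sigma^{(m)}(0)\,d\mu\ +\ \sum_{l=0}^k\frac{l!}{2^{l+1}\,(m+l+1)!}\ \res_l^{(m+l+1)}(0),
\end{equation}
where terms containing a derivative of negative order are omitted.
\end{thm}
\begin{proof}
The statements about poles follow from \eqref{e:division} and a partition of unity, because $\gamma$ vanishes at the non-positive integers.

Split \eqref{e:mellin} at $\mu=1$ and insert \eqref{e:F} in the integral over $[1,\infty)$. We use
$$\int_1^\infty\mu^{\nu-2z-1}\log^l\mu\ d\mu=\frac{l!}{(2z-\nu)^{l+1}}.$$
This gives
$$\zeta(a,z)=\gamma(z)I(z)+\sum_{l=0}^k\frac{l!\ \res_l(z)}{(2z)^{l+1}},$$
where $I$ is holomorphic near $0$. It collects the integral over $[0,1]$, the integral of the remainder, and the terms with $\nu\ge1$.

For $\nu\ge1$ the finite part of $\int_1^\infty\mu^{\nu-1}\log^l\mu\,d\mu$ is $l!/(-\nu)^{l+1}$, and for $\nu=0$ it is zero. Hence
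$$I^{(m)}(0)=\cutoffint_0^\infty(-2\log\mu)^m\,F(\mu)\,\frac{d\mu}{\mu}.$$
By the Leibniz rule $(\gamma I)^{(m)}(0)=\cutoffint_0^\infty\sigma^{(m)}(0)\,d\mu$. Expanding each $\res_l(z)$ in its Taylor series proves \eqref{e:laurent}.
\end{proof}

\begin{rk}
When $k=0$, formula \eqref{e:laurent} multiplied by $m!$ has the form \eqref{e:PS} with $q=-2$. Each additional level of the stratification allows one more residue, differentiated once more.
\end{rk}

\begin{cor}\label{c:torsion}
Let $\Delta_i$ be the Laplacian on $i$-forms. Define $-\log\det\Delta_i$ to be the coefficient of $z$ in the Laurent expansion of $\Tr\,\Delta_i^{-z}$ at zero. Then $\det\Delta_i$, and the logarithm $\frac12\sum_i(-1)^{i+1}\,i\,\log\det\Delta_i$ of the analytic torsion, exist for $d_{\min}$ and $d_{\max}$ on every compact smoothly stratified space with a wedge metric. They are computed by \eqref{e:laurent} with $m=1$.
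\end{cor}

\section{Application to curvilinear polyhedra}

Let $Y$ be a closed Riemannian manifold and $M\subset Y$ a compact set. Assume that each point of $M$ is the centre of a chart in which $M$ is a union of closed coordinate orthants. We apply \S\S1.1--1.3 with $E=T^*Y$ and $\Omega$ the interior of $M$, so that $\Ff$ consists of all real smooth functions. On functions, $d_{\min}$ gives the Dirichlet Laplacian and $d_{\max}$ the Neumann Laplacian.

Our local models are the interiors of unions of closed unit lattice cubes in the torus $\T=(\R/2\Z)^n$, with a smooth metric. The closure of a model is stratified by the components of the model and the open faces in its boundary, and the metric is adapted. So the models satisfy \eqref{e:weyl}, by Proposition \ref{p:weyl}.

The set $\Omega$ satisfies \eqref{e:weyl} too. Indeed, a partition of unity writes the inclusion of ${\rm Dom}\,d\cap{\rm Dom}\,d^*$ in $\Hh$ as a finite sum of maps. Each of them factors through the corresponding inclusion for a model, which lies in a Schatten class. Only finitely many models will occur, and we fix one $p$ for all of them.

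\subsection{Comparison of traces}

Consider two settings $(Y,\Omega)$ and $(Y^\sharp,\Omega^\sharp)$, with the same choice of $d_{\min}$ or $d_{\max}$. Suppose they are identified isometrically over an open set $O$, so that $\Omega\cap O=\Omega^\sharp\cap O$. Let $W$ and $W^\sharp$ be words given by the same expression, with coefficients that agree over $O$.

\begin{lem}\label{l:local}
Let $\varphi$ be a bounded function, and let $\chi,f\in C_c^\infty(O)$ be real. Assume that $f=1$ on $\supp\varphi$, that $\chi=1$ near $\supp f$, and that $|d\chi|,|df|\le1/\eta$. If $W\in\Ww^{p+l}$ with $l\ge1$, then
$$|T(W;\varphi)-T(W^\sharp;\varphi)|\le C\,\|\varphi\|_\infty\,|\mu|^{2p}\,(\eta|\mu|)^{-l},$$
with $C$ independent of $\varphi,\chi,f$ and $\eta$.
\end{lem}
\begin{proof}
Regard multiplication by $\chi$ as a map $\Hh\to\Hh^\sharp$. It respects the domains of $d$ and $d^*$. The proof of \eqref{e:r4} therefore gives
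$$\chi\Pi-\Pi^\sharp\chi=\mu^{-1}\big(\Pi^\sharp\varepsilon_\chi^*\Pi'-\Pi'^\sharp\varepsilon_\chi\Pi\big).$$
Hence $\chi W-W^\sharp\chi$ is a finite sum of terms $\mu^{-1}A^\sharp\varepsilon B$. Here $\varepsilon$ is $\varepsilon_\chi$ or $\varepsilon^*_\chi$, and the words $A^\sharp$ and $B$ together contain at least $p+l-1$ resolvent factors $Q$ or $Q^\sharp$.

If $S=\supp\varphi$, the difference of the traces is $\Tr\big(1_S(\chi W-W^\sharp\chi)\varphi\big)$. Since $\varepsilon f=0$ and $f\varphi=\varphi$,
$$\varepsilon B\varphi=(-1)^{l-1}\,\varepsilon\,({\rm ad}\,f)^{l-1}(B)\,\varphi .$$
By \eqref{e:r4}, each commutator with $f$ inserts one factor of norm at most $(\eta|\mu|)^{-1}$ and removes at most one $Q$. No higher derivative of $f$ appears, because $\varepsilon_f$ commutes with $f$. At least $p$ resolvent factors remain, and H\"older's inequality completes the proof.
\end{proof}

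\subsection{Absence of logarithms}

\begin{thm}\label{t:poly}
Let $M$ be a curvilinear polyhedron, let $d$ be $d_{\min}$ or $d_{\max}$, and let $a\in\Ci(Y,\End(\Lambda T^*Y\otimes\C))$. Then
$$\Tr(a\,e^{-t\Delta})\sim\sum_{j=0}^\infty c_j(a)\,t^{(j-n)/2}.$$
The function $\zeta(a,z)$ is meromorphic on $\C$, has at most simple poles, and is regular at the non-positive integers.
\end{thm}
\begin{proof}
It is enough to show that $\Tr(aQ^K)$ has an expansion in powers $\mu^\nu$, with $\nu\le n$ an integer, up to any prescribed order once $K$ is large. The contour integral in the proof of Theorem \ref{t:heat} then gives the heat expansion, and its Mellin transform gives the statements about $\zeta$.

\vskip 1mm

{\it Reduction to models.} By a partition of unity we need only consider $T(aQ^K;\varphi)$ with $\varphi$ supported in a small neighbourhood $O$ of the centre of a chart. We take $O\subset(-\frac12,\frac12)^n$. Let $\mathcal S\subset\{+,-\}^n$ be the set of orthants that make up $M$ in this chart. We split $\varphi$ into its restrictions to these orthants. After reflecting coordinates, it suffices to treat $1_+\varphi$, where $1_+$ is the characteristic function of the positive orthant and $(+,\ldots,+)\in\mathcal S$.

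Extend the metric and $a$ smoothly from a neighbourhood of $\overline O$ to $\T$. The torus is divided into $2^n$ unit cubes, indexed by the signs of $x\in(-1,1)^n$. For $I\subset\{1,\ldots,n\}$, call a sign vector {\it $I$-admissible} if it belongs to $\mathcal S$ once its entries outside $I$ are replaced by $+$. Let $\Omega_I$ be the interior of the union of the closed cubes with $I$-admissible sign vector. These sets have three properties.
\begin{enumerate}
\item $\Omega_{\{1,\ldots,n\}}$ agrees with $\Omega$ near $\overline O$.
\item $\Omega_I$ is invariant under translation in $x_j$ for $j\notin I$.
\item $\Omega_I$ and $\Omega_{I\cup\{i\}}$ agree on $\{0<x_i<1\}$.
\end{enumerate}

Let $T_I$ denote the trace for $\Omega_I$. For $F\subset\{1,\ldots,n\}$ put
$$Z_F(W;\varphi)=\sum_{I\subset F}(-1)^{|F\setminus I|}\ T_I(W;1_+\varphi),$$
where $W$ is given by the same expression in every term. By inclusion and exclusion,
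$$T_{\{1,\ldots,n\}}(W;1_+\varphi)=\sum_FZ_F(W;\varphi).$$
By (1) and Lemma \ref{l:local}, the left side differs from the trace on $\Omega$ by $O(|\mu|^{2p-l})$ if $W\in\Ww^{p+l}$. So it remains to expand each $Z_F$.

Fix $F$ and put $b=n-|F|$. Let $\Gg^r_l$ be the span of the functions
$$\mu^{-j}Z_F(W;x^\beta\varphi),\qquad W\in\Ww^r,\quad\varphi\in C_c^\infty(O),\quad j+|\beta|=l,$$
where $j\ge0$ and $x^\beta$ is a monomial in the variables $x_i$, $i\in F$.

\vskip 1mm

{\it A single order function.} Take real $\chi,\chi'\in C_c^\infty((-1,1)^n)$ with $\chi=1$ near $\overline O$ and $\chi'=1$ near $\supp\chi$. Set
$$\Eu=\chi\sum_{j=1}^n\Ll_{\chi'x_j\dd_j}-\sum_{j\notin F}\chi x_j\,\Ll_{\chi'\dd_j}.$$
The fields $\chi'x_j\dd_j$ preserve every cube. By (2), the fields $\chi'\dd_j$ with $j\notin F$ preserve $\Omega_I$ for all $I\subset F$. We have
$$\Eu\,dx_j=\chi\,dx_j,\qquad N=\chi\sum_{i\in F}x_i\dd_i,\qquad c=-b\chi+\sum_{i\in F}x_i\dd_i\chi .$$
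So for each $I\subset F$, $\Eu$ is an Euler operator on $\Omega_I$ of weight $\chi$ and dimension $b$, modulo the functions $\chi'x_i$, $i\in F$. The words $W'_i$ and $W''$ of Proposition \ref{p:main} are given by the same expressions for all these $I$.

Identity \eqref{e:main} remains true for the test function $1_+x^\beta\varphi$, with $N1_+=0$. To see this, approximate $1_+$ by $\prod_j\psi(x_j/\epsilon)$, where $\psi$ is smooth, vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. The image of this product under $N$ is bounded and tends to zero pointwise. The traces converge because bounded pointwise convergence of functions implies strong convergence of the multiplication operators.

On $O$ we have $N(x^\beta\varphi)=|\beta|x^\beta\varphi+\sum_{i\in F}x_ix^\beta\dd_i\varphi$ and $c=-b$. Summing \eqref{e:main} over $I\subset F$ with signs therefore gives
\begin{equation}\label{e:single}
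(\theta+l-b)\,\Gg_l^r\subset\Gg_{l+1}^{r-2},\qquad r\ge p+2 .
\end{equation}

\vskip 1mm

{\it The remainder.} We claim that for $l\ge1$ the elements of $\Gg_l^{p+l}$ are $O(|\mu|^{2p-l/2})$. Put $\eta=|\mu|^{-1/2}$. Divide the positive orthant into disjoint measurable sets $S_0$ and $S_i$, $i\in F$. They are chosen so that $x_i<\eta$ for all $i\in F$ on $S_0$, and $x_i\ge\eta$ on $S_i$.

On $S_0$ we have $|x^\beta|\le\eta^{|\beta|}$. By \eqref{e:bound}, $S_0$ contributes $O(|\mu|^{2p-|\beta|/2})$ to $Z_F(W;x^\beta\varphi)$.

On $S_i$, pair the terms $I$ and $I\cup\{i\}$ of $Z_F$, which have opposite signs. By (3), Lemma \ref{l:local} applies with cut-off functions of $x_i$ whose derivatives are $O(1/\eta)$. So $S_i$ contributes $O(|\mu|^{2p-l/2})$. Multiplying by $\mu^{-j}$ proves the claim.

\vskip 1mm

Now let $J\ge1$ and $K\ge p+3J$. By \eqref{e:single} and the claim,
$$\prod_{l=0}^{J-1}(\theta+l-b)\ Z_F(aQ^K;\varphi)=O(|\mu|^{2p-J/2}).$$
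The roots of this polynomial are simple. Lemma \ref{l:ode} gives an expansion of $Z_F$ in the powers $\mu^{b-l}$ with no logarithms, and $J$ is arbitrary.
\end{proof}

\begin{rk}
The proof shows that a face of dimension $b$ contributes only the powers $t^{(l-b)/2}$, $l\ge0$. On a curvilinear polyhedron the determinant in Corollary \ref{c:torsion} is thus given by the usual formula $\exp(-\zeta'(0))$.
\end{rk}

\section*{Appendix A: Proof of Proposition \ref{p:euler}}

We use the identity
$$\Ll_{fV}\omega-f\Ll_V\omega=\omega(V)\,df$$
for $1$-forms $\omega$. On $X$ it shows that $\Vv$ is a module over $\Ff$.

It is enough to construct the operators on an open set $U\ni\mm$ which carries functions $\chi,\chi'\in\Ff$ of compact support, with $\chi=1$ near $\mm$ and $\chi'=1$ near $\supp\chi$. Indeed, let $\sum f_\alpha\Ll_{V_\alpha}$ satisfy \eqref{e:euler} on $U$, with data $w,b,v$. Consider $\sum\chi f_\alpha\Ll_{\chi'V_\alpha}$. This multiplies the operator and $N$ by $\chi$, and replaces $c$ by $\chi c+N\chi$. So it is an Euler operator on $X$ of weight $\chi w$ and dimension $b$ modulo $\chi'v$. In a neighbourhood \eqref{e:chart} we may take $\chi$ and $\chi'$ to be functions of $(y,x)$, since $L$ is compact.

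We argue by induction on $h$. If $h=0$, take interior coordinates $y$ and
$$\Eu_y=\sum_j\big(\Ll_{y_j\dd_{y_j}}-y_j\Ll_{\dd_{y_j}}\big).$$
This is the identity on $1$-forms, and has $N=0$ and $c=-n$. So we may take $w_0=1$ and $v_0=0$. In dimension zero the sum is empty and the conditions still hold.

Let $h>0$ and work in \eqref{e:chart}. The projection of $\mm$ to $L$ lies on $h-1$ boundary hypersurfaces. The wedge forms are generated by $dy_j$, $dx$ and $x\omega$, with $\omega\in\Gamma(\wT L)$. If $f\in\Ff(L)$, then $d(xf)=f\,dx+x\,df$ is a wedge form, so $xf\in\Ff$ on $U$.

The fields $\dd_{y_j}$, $y_j\dd_{y_j}$ and $x\dd_x$, and the fields in $\Vv(L)$, are tangent to the boundary and preserve wedge forms. The same holds for $fx\dd_x$ with $f\in\Ff(L)$, because
$$\Ll_{fx\dd_x}dy_j=0,\qquad\Ll_{fx\dd_x}dx=d(xf),\qquad\Ll_{fx\dd_x}(x\omega)=f\,x\omega .$$

For the deepest stratum take
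$$\Eu_0=\Eu_y+\Ll_{x\dd_x},$$
where $\Eu_y$ is formed with the $b$ coordinates $y$. It fixes each of the generators, and has $N=x\dd_x$ and $c=-b$. Since $\Eu_0(\psi\eta)=(N\psi)\eta+\psi\,\Eu_0\eta$ for any function $\psi$ and $1$-form $\eta$, it is an Euler operator of weight $1$ and dimension $b=b_0$ modulo $x$.

For the other strata, let $\Eu^L=\sum f_\alpha\Ll_{V_\alpha}$ be one of the operators on $L$ given by the induction. Let it have weight $w$ and dimension $b'$ modulo $v$, with associated $N^L$ and $c^L$. On $U$ put
$$\Eu=\sum_\alpha(xf_\alpha)\,\Ll_{V_\alpha}\ +\ xw\,\Eu_y\ +\ \big(\Ll_{wx^2\dd_x}-x\,\Ll_{wx\dd_x}\big).$$
All its coefficients lie in $\Ff$, and all its fields are of the kinds just listed or their multiples by elements of $\Ff$. The last bracket sends a $1$-form $\eta$ to $\eta(wx\dd_x)\,dx$. Hence
$$\Eu\,dy_j=xw\,dy_j,\qquad\Eu\,dx=xw\,dx,\qquad\Eu(x\omega)=x\cdot x\,\Eu^L\omega .$$
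Moreover
$$N=xN^L,\qquad c=xc^L-b\,xw-xw .$$
So $\Eu$ is an Euler operator of weight $xw$ and dimension $b+1+b'$ modulo $xv$. The number $b+1+b'$ is the dimension of the corresponding stratum of $X$, and it equals $n$ for the last operator.

Near $\mm$ the first of these weights is $x$, which is $v_0$. The remaining relations between weights and errors are inherited from $L$. This completes the induction.\qed

\section*{Appendix B: Proof of Lemma \ref{l:ode}}

We use induction on the degree of $D$, the case of degree zero being trivial. Write $D(\xi)=\widetilde D(\xi)(\xi-\nu_0)$. The inductive hypothesis for $\widetilde D$ gives an expansion of $(\theta-\nu_0)F$.

The equation $(\theta-\nu_0)u=\mu^\nu P(\log\mu)$ has a solution $u=\mu^\nu\widetilde P(\log\mu)$. Here $\deg\widetilde P=\deg P$ if $\nu\ne\nu_0$, and $\deg\widetilde P=\deg P+1$ if $\nu=\nu_0$. Subtracting these solutions from $F$ leaves a holomorphic function $F_1$ with
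$$\dd_\mu\big(\mu^{-\nu_0}F_1\big)=O(|\mu|^{\beta+\epsilon-\nu_0-1})\qquad\text{for every }\epsilon>0 .$$

If $\nu_0\le\beta$, integrate from $\mu=1$, along the unit circle and then along a ray. This gives $F_1=O(|\mu|^{\beta+\epsilon})$.

If $\nu_0>\beta$, take $\epsilon<\nu_0-\beta$. Then $\mu^{-\nu_0}F_1$ has a limit $C$ along each ray. The limit does not depend on the ray, because the integrals over large circular arcs tend to zero. Integrating from infinity gives $F_1=C\mu^{\nu_0}+O(|\mu|^{\beta+\epsilon})$.\qed

\end{document}
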